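\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\Sk}{\mathfrak S_k}

\title[Non-equatorial minimal hyperspheres]{Existence of non-equatorial minimal hyperspheres in almost all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $k\geq 3$ and all sufficiently large $p$, the round sphere of dimension $kp$ contains an embedded minimal hypersphere which is not an equator. Hence Chern's spherical Bernstein problem has a negative answer for a set of dimensions of density one, and in particular in almost every odd dimension. The examples are found inside a family of hyperspheres whose mean curvature is prescribed by a function supported away from the boundary of an orbit space.
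\end{abstract}

\maketitle

\section{Introduction}

A basic question about minimal hypersurfaces is how far their topology determines their geometry. Almgren \cite{Alm} and Calabi \cite{Cal} proved that a minimal two-sphere in the round $S^3$ is an equator. In his 1970 ICM address \cite{Chern}, S.-S. Chern asked for the higher dimensional statement, now known as the spherical Bernstein problem.

\begin{problem}[Chern]\label{prob}
Let $\Sigma$ be an embedded minimal hypersurface of the round sphere $S^N$ which is diffeomorphic to $S^{N-1}$. Must $\Sigma$ be an equator?
\end{problem}

The first counterexamples are due to Hsiang, for $N=4,5,6$ in \cite{Hs1} and for $N=7,8,10,12,14$ in \cite{Hs2}. Hsiang--Sterling \cite{HS} found further examples in even dimensions, and Tomter \cite{Tom} treated all even $N\geq4$. Recently, Wang--Wang--Zhou \cite{WWZ} gave a new construction in $S^4$ by equivariant min--max theory. To our knowledge, Problem \ref{prob} has remained open in every odd dimension $N\geq 9$.

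There is a reason for this gap. The constructions of Hsiang, Sterling and Tomter reduce the problem to an ODE by means of an isoparametric foliation of the equator $S^{N-1}$. In high dimensions they use foliations with four distinct principal curvatures, and these exist only when $N$ is even. In this paper we work with orbit spaces of higher dimension, and we obtain counterexamples for both parities.

\begin{theorem}\label{thm:main}
For every integer $k\geq 3$ there is $p_0(k)$ such that, for all $p\geq p_0(k)$, the round sphere $S^{kp}$ contains a smooth embedded minimal hypersurface which is diffeomorphic to $S^{kp-1}$ and is not an equator.

In particular, Problem \ref{prob} has a negative answer for all but finitely many multiples of $3$, all but finitely many multiples of $5$, and so on.
\end{theorem}

Different divisors $k$ of the dimension give different hyperspheres. This leads to the following consequence.

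\begin{theorem}\label{thm:density}
Let $\ell\geq1$. The set of $N$ for which $S^N$ contains at least $\ell$ pairwise non-congruent, non-equatorial, embedded minimal hyperspheres has natural density one.
\end{theorem}

These results do not decide Problem \ref{prob} in every dimension. Prime dimensions are not reached, and we give no explicit value for $p_0(k)$.

Both theorems are deduced from an existence result for prescribed mean curvature. Let $O(p)^k$ act on $S^{kp}\subset(\R^p)^k\times\R$ in the standard way.

\begin{theorem}\label{thm:pmc}
Let $k\geq3$ and let $p$ be sufficiently large. There are a smooth invariant function $h$ on $S^{kp}$, vanishing near all singular orbits, and a continuous family $\{\Sigma_\sigma\}_{|\sigma|\leq\sigma_0}$ of invariant, non-equatorial, embedded hyperspheres, such that $\Sigma_\sigma$ has mean curvature $\lambda_p(\sigma)h$. The function $\lambda_p$ is continuous and $\lambda_p(-\sigma_0)\lambda_p(\sigma_0)<0$.
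\end{theorem}

\subsection*{Overview of strategy}
The orbit space is a $k$-dimensional ball with corners. By the reduction of Hsiang--Lawson \cite{HL}, we are looking for a free boundary minimal disk in this ball, for a weighted area that degenerates along the boundary. As $p\to\infty$ the weight concentrates at the center of the ball. After rescaling it tends to a Gaussian, as in the classical Poincar\'e limit; here the limit is
\[ e^{-|w|^2-t^2/2},\qquad (w,t)\in\R^{k-1}\times\R. \]
This weight is invariant under all rotations of $w$, although the orbit space is not. We can therefore find a non-flat minimal disk $Z$ in the limit space by a shooting argument, in the spirit of \cite{Hs1,HS,Tom}.

Two difficulties arise in passing back to finite $p$. The limit carries no information about the boundary of the orbit space, and we do not know that $Z$ is nondegenerate. We handle the first with estimates for minimal graphs, and the second with a prescribing function like the one in the work of Sarnataro--Stryker--Wang--Zhou \cite{SSWZ} on free boundary minimal disks. They replace the minimal surface equation by a prescribed mean curvature equation whose prescribing function vanishes near the boundary, so that no new boundary theory is required, and they choose this function through its pairing with an eigenfunction of the Jacobi operator. We use a similar device in a perturbation argument rather than in min--max theory. Our function $h$ lives in a fixed compact part of the limit space. Near the boundary our hypersurfaces are then exactly minimal graphs over the equator, which obey estimates independent of $p$. The pairing of $h$ with a Jacobi field makes the linearized problem invertible, and the shooting argument forces the coefficient of $h$ to change sign. Absorbing a cokernel by compactly supported functions is also familiar from the gluing constructions of Kapouleas \cite{Kap}.

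\subsection*{Organization}
Section \ref{sec:pre} describes the orbit space, its limit, and minimal graphs over the equator. In Section \ref{sec:model} we construct $Z$ and study its Jacobi fields. The three theorems are proved in Section \ref{sec:existence}. Appendices \ref{app:radius} and \ref{app:osc} contain two ODE estimates used in the shooting argument.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
The integer $k\geq3$ is fixed, and constants may depend on it.
\begin{itemize}
\item $N=kp$, and from now on $S^N$ is the sphere of radius $\sqrt N$ in $(\R^p)^k\times\R$. Its points are written $(x,x_0)$ with $x=(x_1,\dots,x_k)$, and $S=\{x_0=0\}$ is its equator.
\item $\Sk$ is the symmetric group, and $G=O(p)^k\rtimes\Sk$ acts on $x$.
\item $E=\{w\in\R^k:\sum w_i=0\}$, and $\rho=|w|$ for $w\in E$.
\item $\mu=k-2\geq1$, and
\[ m_0(\rho)=\rho^\mu e^{-\rho^2},\qquad b(\rho)=(\log m_0)'=\frac\mu\rho-2\rho,\qquad \rho_0=\sqrt{\mu/2}. \]
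Thus $m_0$ has its maximum at $\rho_0$.
\item $Y_r$ is the space of $\Sk$-invariant $C^{2,1/2}$ functions on $\{\rho=r\}\subset E$.
\end{itemize}

\subsection{The orbit space and its limit}
Away from the poles $\{x=0\}$, the $O(p)^k$-orbits are parametrized by
\[ w_i=\frac{\sqrt p}{2}\Big(\frac{k|x_i|^2}{|x|^2}-1\Big),\qquad t=\frac{\sqrt N\,x_0}{|x|}. \]
The principal orbits correspond to $T_p\times\R$, where $T_p=\{w\in E:w_i>-\sqrt p/2\text{ for all }i\}$. Their union is diffeomorphic to $T_p\times\R\times(S^{p-1})^k$. The quotient metric and, up to a constant factor, the volume of the orbits are
\[
g_p=\frac{dt^2}{(1+t^2/N)^2}+\frac1{1+t^2/N}\sum_i\frac{dw_i^2}{1+2w_i/\sqrt p},
\]
\[
\vartheta_p=\Big(1+\frac{t^2}N\Big)^{-\frac{N-k}2}\prod_i\Big(1+\frac{2w_i}{\sqrt p}\Big)^{\frac{p-1}2}.
\]
By \cite{HL}, the mean curvature of an invariant hypersurface equals the $\vartheta_p$-weighted mean curvature $H_p$ of its image in $(T_p\times\R,g_p)$. The simplices $T_p$ exhaust $E$. Since $\sum w_i=0$, we have
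\begin{equation}\label{eq:limit}
g_p\to |dw|^2+dt^2,\qquad \vartheta_p\to e^{-\rho^2-t^2/2}
\end{equation}
smoothly on compact subsets of $E\times\R$. We write $H_\infty$ for the weighted mean curvature in the limit.

\subsection{Minimal graphs over the equator}
Let $u$ be a function on a domain in $S$. The cone over the hypersurface $\{t=u\}$ is the Euclidean graph of the one-homogeneous extension $U$ of $u$, and $|\nabla U|^2=|\nabla u|^2+u^2/N$. So the hypersurface is minimal if and only if
\begin{equation}\label{eq:graph}
\operatorname{div}\Big(\frac{\nabla u}W\Big)+\Big(1-\frac1N\Big)\frac uW=0,\qquad W=\sqrt{1+|\nabla u|^2+u^2/N}.
\end{equation}
We normalize the measure on $S$ so that its push-forward to $E$ has density $1$ at $w=0$. These densities converge to $e^{-\rho^2}$. We also allow $p=\infty$. In that case $S$ means $E$ with the measure $e^{-\rho^2}dw$, the divergence is the weighted one, and $1/N=0$; then \eqref{eq:graph} is the equation $H_\infty=0$.

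We write $\|\cdot\|$ for the $L^2$ norm, and say that $v$ has \emph{finite energy} if $\|\nabla v\|+\|\rho v\|<\infty$. Fix $\eta\in(0,\frac1{100})$ and $R_0$ so that
\begin{equation}\label{eq:constants}
32\sqrt k\,\eta^2\leq\frac18,\qquad \frac{2\sqrt k}{R_0}+\frac{4k}{R_0^2}\leq\frac18 .
\end{equation}
For $R\geq R_0$ let $D_p=\{\rho\geq R\}\subset S$. We always take $p$ so large that $\{\rho\leq R+2\}\subset T_p$.

\begin{lemma}\label{lem:hardy}
Let $p\leq\infty$. If $v$ has finite energy on $D_p$ and vanishes on $\partial D_p$, then $\|\rho v\|\leq2\sqrt k\,\|\nabla v\|$.
\end{lemma}
\begin{proof}
For finite $p$, each $w_i$ is a spherical harmonic of degree two, so $\Delta w_i=-2w_i$. Moreover $\sum|\nabla w_i|^2=k(1-\sum|x_i|^4/|x|^4)\leq k$. Hence $|\nabla\rho|^2\leq k$, and $-\Delta\rho^2\geq4\rho^2-2k\geq2\rho^2$ on $D_p$. The same inequalities hold for $p=\infty$. Integrating by parts,
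\[ 2\|\rho v\|^2\leq-\int v^2\Delta\rho^2\leq4\sqrt k\,\|\rho v\|\,\|\nabla v\|.\qedhere \]
\end{proof}

\begin{definition}
A function $u$ on a subset of $D_p$ is \emph{admissible} if $|\nabla u|^2+u^2/N\leq4\eta^2$ and $|u|\leq8\eta\rho$.
\end{definition}

\begin{lemma}\label{lem:coercive}
Let $p\leq\infty$, and let $D$ be $D_p$ or $\{R\leq\rho\leq R+1\}$. Two admissible solutions of \eqref{eq:graph} on $D$ with the same boundary values coincide. The bilinear form $B$ of the linearization at an admissible solution is bounded in the energy norm, uniformly in $p$, and $B(v,v)\geq\frac14\|\nabla v\|^2$ for all $v$ of finite energy vanishing on $\partial D$.
\end{lemma}
\begin{proof}
Regard $W$ as a function of $(z,\xi)=(u,\nabla u)$. At each point the admissible values of $(z,\xi)$ form a convex set, on which
\[ \partial_\xi(\xi/W)\geq\tfrac12,\qquad|\partial_z(\xi/W)|\leq1,\qquad|\partial_z(z/W)|\leq1,\qquad|\partial_\xi(z/W)|\leq16\eta^2\rho, \]
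and also $|\partial_\xi(\xi/W)|\leq1$. This gives the boundedness of $B$, and
\[ B(v,v)\geq\tfrac12\|\nabla v\|^2-\|v\|\|\nabla v\|-\|v\|^2-16\eta^2\|\rho v\|\|\nabla v\|\geq\tfrac14\|\nabla v\|^2 \]
by Lemma \ref{lem:hardy} and \eqref{eq:constants}. The difference of two admissible solutions has finite energy. It solves a linear equation whose coefficients are averages of the ones above, so it vanishes.
\end{proof}

\begin{lemma}\label{lem:ends}
Let $p=\infty$ and $|c|<\eta R/10$. There is a radial admissible solution $u_c$ on $D_\infty$ with $u_c(R)=c$ and $|u_c'|\leq\eta/2$. The map $c\mapsto u_c'\in L^\infty$ is real analytic. If $c>0$, then $u_c'>0$ and $u_c$ is unbounded.
\end{lemma}
\begin{proof}
In terms of $y=u'/W$, the radial equation is $(m_0y)'=-m_0u\sqrt{1-y^2}$. We solve
\begin{equation}\label{eq:integral}
y(\rho)=\frac1{m_0(\rho)}\int_\rho^\infty m_0\,u\sqrt{1-y^2}\,dr,\qquad u(r)=c+\int_R^r\frac{y}{\sqrt{1-y^2}} .
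\end{equation}
For $r\geq R$ we have $b(r)\leq-\frac32r$, so $\int_\rho^\infty r\,m_0\,dr\leq\frac23m_0(\rho)$. Allow $c$ and $y$ to be complex, with $\sup|y|\leq\eta/4$. Then $|u\sqrt{1-y^2}|\leq0.36\,\eta r$, and this quantity is Lipschitz in $y\in L^\infty$ with constant $1.1\,r$. So \eqref{eq:integral} defines a contraction of the ball $\sup|y|\leq\eta/4$, and its fixed point is holomorphic in $c$.

For $c>0$ the contraction preserves the set of real $y\geq0$. Then $u\geq c$, and \eqref{eq:integral} bounds $y$ below by a positive multiple of $1/\rho$.
\end{proof}

\section{A minimal disk in the limit space}\label{sec:model}

\subsection{Hypersurfaces of revolution}
An $O(E)$-invariant hypersurface in $E\times\R$ is generated by a curve $(\rho(s),t(s))$. Parametrize it by arclength, with $\dot\rho=\cos\alpha$ and $\dot t=\sin\alpha$, and use the normal $n=(-\sin\alpha,\cos\alpha)$. We fix the sign of the mean curvature so that
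\begin{equation}\label{eq:H}
H_\infty=\dot\alpha+b(\rho)\sin\alpha+t\cos\alpha .
\end{equation}
Put $m=m_0(\rho)e^{-t^2/2}$, $I=m_0\sin\alpha$ and $P=m\dot\alpha$. When $H_\infty=0$, direct differentiation gives
\begin{equation}\label{eq:IP}
\dot I=-t\,m_0\cos^2\alpha,\qquad \dot P=\Big(1+\frac\mu{\rho^2}\Big)m\sin\alpha\cos\alpha .
\end{equation}
Where $0<\alpha<\pi$, the curve is a graph $\rho=f(t)$. With $\theta=\arctan f'=\frac\pi2-\alpha$, the equation $H_\infty=0$ reads
\begin{equation}\label{eq:f}
\theta'=\frac{f''}{1+f'^2}=tf'+b(f),\qquad\text{and}\qquad \theta'=-\frac P{m\sin\alpha}.
\end{equation}
Unless $f\equiv\rho_0$, all critical points of $f$ are nondegenerate. We have $f>\rho_0$ at maxima and $f<\rho_0$ at minima.

\begin{lemma}\label{lem:last}
Let $f>0$ solve \eqref{eq:f} on an interval $[t_1,T)$ which is maximal to the right. Suppose that $f'$ has no zero. Then one of the following holds as $t\to T$:
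\begin{enumerate}
\item[(i)] $T<\infty$, $f$ has a finite positive limit, and $\alpha$ tends to $0$ or $\pi$;
\item[(ii)] $T<\infty$ and $f\to0$;
\item[(iii)] $f\to\infty$ and $f'\to\infty$.
\end{enumerate}
Moreover, if $f'>0$ then $f''>0$.
\end{lemma}
\begin{proof}
Suppose $f'>0$, so that $P$ is strictly increasing. If $P\geq0$ somewhere, then eventually $\theta'\leq-ce^{t^2/2}$ with $c>0$. This forces $T<\infty$ with $f$ and $f'$ bounded, contrary to maximality. Hence $P<0$ and $f''>0$. If $f$ is bounded, we are in case (i). Otherwise $f\to\infty$. If $f'$ had a finite limit $q>0$, then $T=\infty$ and $tf'+b(f)\sim-qt$, contradicting $f''>0$. So (iii) holds.

Suppose $f'<0$, so that $P$ is strictly decreasing. Either $f$ is concave, or eventually $\theta'\geq ce^{t^2/2}$. In both cases $T<\infty$. The arc then has finite length, and (i) or (ii) holds.
\end{proof}

\subsection{Shooting from the axis}
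For each $a$ there is a unique solution of $H_\infty=0$ which leaves the axis orthogonally at $(0,-a)$. Near the axis it is obtained by a contraction as in \eqref{eq:integral}, with $-\int_0^\rho$ in place of $\int_\rho^\infty$. It depends analytically on $a$ and generates a smooth hypersurface.

For $a>0$, let $\rho=f_a(t)$ be its maximal initial arc with $\rho>0$ and $0<\alpha<\pi$. By \eqref{eq:IP}, $I$ is nondecreasing while $t<0$, so $f_a$ is defined beyond $t=0$. Also $f_a''<0$ near the axis, so by Lemma \ref{lem:last} the function $f_a$ has a first critical point, which is a maximum. The next two lemmas are proved in the appendices.

\begin{lemma}\label{lem:radius}
If $f_a$ has at least two critical points, then its value at the first one is less than $\sqrt{\mu+3}$.
\end{lemma}

\begin{lemma}\label{lem:osc}
For all large $a$, the function $f_a$ has at least three critical points.
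\end{lemma}

Let $\mc A$ be the open set of $a>0$ for which $f_a$ has at least three critical points. Let $\mc Z$ be the set of $a>0$ for which $f_a$ has exactly two critical points and then satisfies (iii).

\begin{lemma}\label{lem:astar}
There is $a_*\in\mc Z$ such that all slightly larger $a$ belong to $\mc A\cup\mc Z$, while some $a<a_*$ arbitrarily close to $a_*$ do not.
\end{lemma}
\begin{proof}
We first show that $\mc A\cup\mc Z$ is closed in $(0,\infty)$. Let $a\notin\mc A\cup\mc Z$. Then $f_a$ has at most two critical points and ends as in (i) or (ii), at a time $T>0$. In case (i) we have $\dot\alpha=\mp T\neq0$ at the endpoint, so all nearby curves behave in the same way.

In case (ii) there is just one critical point, and $I\to0$ at the end. Given $\epsilon>0$, every sufficiently close curve therefore contains a point, preceded by just one critical point, where $t>T/2$, $\rho<\rho_0/2$ and $I<\epsilon$. If its parameter were in $\mc A\cup\mc Z$, this curve would later cross the strip $\rho_0/2\leq\rho\leq\rho_0$ with $0<I<\epsilon$. For small $\epsilon$ this gives $|\cos\alpha|\geq\frac12$ in the strip. By \eqref{eq:IP}, $I$ would then drop by at least $\frac T4\int_{\rho_0/2}^{\rho_0}m_0$, which is impossible for small $\epsilon$. This proves closedness.

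As $a\to0$ the curves converge on compact sets to the line $t=0$. By Lemma \ref{lem:radius}, small values of $a$ are not in $\mc A\cup\mc Z$. Choose $a_1\in\mc A$ by Lemma \ref{lem:osc}, and set
\[ a_*=\sup\{a<a_1:a\notin\mc A\cup\mc Z\}. \]
Since $\mc A$ is open and $\mc A\cup\mc Z$ is closed, $a_*$ has the stated properties.
\end{proof}

Let $Z\subset E\times\R$ be the hypersurface generated by $f_{a_*}$, together with its tip $o=(0,-a_*)$. It is embedded and diffeomorphic to $\R^{k-1}$. As $t$ increases, its radius grows to a maximum, shrinks to a waist, and then tends to infinity.

By Lemmas \ref{lem:last} and \ref{lem:radius}, the part of $Z$ in $\{\rho^2\geq\mu+3\}$ is a radial graph $t=u_*(\rho)$ with $u_*'>0$ and $u_*'\to0$. We now fix $R\geq R_0$ so large that
\[ c_*:=u_*(R)\in(0,\eta R/10),\qquad u_*'<\eta/2\ \text{ on }[R,\infty). \]
By Lemma \ref{lem:coercive}, $u_*=u_{c_*}$ on $[R,\infty)$. For $a$ near $a_*$, the curve passes two critical points and then crosses $\rho=R$, at a height $c(a)$ and with a slope $dt/d\rho=d(a)$. Define
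\[ M(a)=d(a)-u'_{c(a)}(R). \]

\begin{proposition}\label{prop:sign}
The function $M$ has an isolated zero at $a_*$ and changes sign there.
\end{proposition}
\begin{proof}
Consider the solution starting from $\rho=R$ with height $c$ and slope $d$, where $|c-c_*|<\epsilon$ and $|d-u_c'(R)|<\epsilon$. By Lemma \ref{lem:last} there are three possibilities: it reaches a critical point of $f$, it ends as in (i) without doing so, or it satisfies (iii) without doing so. The first two are open conditions on $(c,d)$. In the third case the solution is a concave increasing graph $t=u(\rho)$, hence admissible, so $d=u_c'(R)$ by Lemma \ref{lem:coercive}. Conversely, $d=u_c'(R)$ gives the third case, since $u_c'>0$. It follows that only one of the first two possibilities occurs on each of the connected sets $\{d>u_c'(R)\}$ and $\{d<u_c'(R)\}$.

In particular, near $a_*$ we have $M(a)=0$ if and only if $a\in\mc Z$. The function $M$ is analytic, and it is not identically zero by Lemma \ref{lem:astar}. So $a_*$ is an isolated zero. By the same lemma, the first possibility occurs to the right of $a_*$, and the second occurs arbitrarily close to $a_*$ on the left. Hence $M$ has opposite signs on the two sides.
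\end{proof}

\subsection{Jacobi fields}
The linearization of $H_\infty$ at $Z$ under normal variations is
\[ L=L_0+\rho^{-2}\Delta_{S^{\mu}},\qquad L_0v=\frac1m\frac{d}{ds}(m\dot v)+Qv,\]
where
\[ Q=\dot\alpha^2+\frac{\mu\sin^2\alpha}{\rho^2}+2\sin^2\alpha+\cos^2\alpha. \]
The first two terms of $Q$ are the squared norm of the second fundamental form. The last two are the Hessian of $\rho^2+t^2/2$ in the direction $n$. From \eqref{eq:H} and \eqref{eq:IP} we obtain
\begin{equation}\label{eq:translation}
L_0(\sin\alpha)=\Big(2+\frac\mu{\rho^2}\Big)\sin\alpha,\qquad L_0(\rho\sin\alpha)=\frac{2\mu}\rho\sin\alpha+2\dot\alpha\cos^2\alpha .
\end{equation}
The first identity says that translations of $E$ give eigenfunctions of $L$, just as for self-shrinkers \cite{CM}.

\begin{proposition}\label{prop:jacobi}
Let $y$ be a smooth $\Sk$-invariant function on $Z$ which is square integrable for the weight $e^{-\rho^2-t^2/2}$. If $Ly$ is $O(E)$-invariant, then so is $y$.
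\end{proposition}
\begin{proof}
The group $\Sk$ acts irreducibly on $E$. So it fixes no nonzero linear form, and no quadratic form other than the multiples of $\rho^2$. Hence every nonconstant spherical harmonic occurring in $y$ has degree $l\geq3$, and eigenvalue $\Lambda=l(l+\mu-1)\geq3\mu+6$. Its coefficient $v(s)$ satisfies
\[ L_0v=\Lambda\rho^{-2}v,\qquad \int mv^2\,ds<\infty,\qquad v=O(s)\ \text{ at the tip}. \]

Let $\rho_-$ be the radius of the waist. Define $z=\rho_-\sin\alpha$ before the waist and $z=\rho\sin\alpha$ after it. This function is positive and locally $C^{1,1}$ for $s>0$. Before the waist, $\rho^2<\mu+3$ by Lemma \ref{lem:radius}. After it, $\dot\alpha<0$ by Lemma \ref{lem:last}. On both parts, \eqref{eq:translation} therefore gives
\[ L_0z-\Lambda\rho^{-2}z=-\omega z\qquad\text{with }\omega>0. \]
Let $\chi$ be a cutoff function with compact support in $(0,\infty)$. Integrating by parts, first with the equation for $z$ and then with the equation for $v$, we get
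\[ \int m\,\omega\,\chi^2v^2\leq\int m\Big(\Big|\frac{d}{ds}(\chi v)\Big|^2-(Q-\Lambda\rho^{-2})\chi^2v^2\Big)=\int m\,\dot\chi^2v^2 . \]
The right side tends to zero for standard cutoffs increasing to $1$. Thus $v=0$.
\end{proof}

\section{Existence of minimal hyperspheres}\label{sec:existence}

\subsection{Minimal graphs near the singular orbits}
For finite $p$, the domain $D_p$ is a smooth compact manifold with boundary. All singular orbits of $S$ lie in its interior. For $\chi\in Y_R$, Lemma \ref{lem:coercive} and the Lax--Milgram theorem give a unique finite energy solution on $D_\infty$ of the linearization of \eqref{eq:graph} at $u_*$, with boundary values $\chi$. Denote its restriction to $\{\rho=R+1\}$ by $\mc E'\chi$. By interior estimates, every $C^j$ norm of $\mc E'\chi$ is controlled by the $C^1$ norm of $\chi$. In particular $\mc E':Y_R\to Y_{R+1}$ is compact.

\begin{proposition}\label{prop:exterior}
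There is $\delta>0$ such that the following holds for all large finite $p$. For each $\psi\in Y_R$ with $\|\psi-c_*\|_{Y_R}<\delta$, equation \eqref{eq:graph} has an admissible solution $u_{p,\psi}$ on $D_p$ with boundary values $\psi$. It is $G$-invariant, nonnegative, and $C^1$ in $\psi$. Let $\mc E_p(\psi)\in Y_{R+1}$ be its restriction to $\{\rho=R+1\}$. Then:
\begin{enumerate}
\item if $p\to\infty$ and $\psi$ tends to a constant $c$, then $u_{p,\psi}\to u_c$ smoothly on compact subsets of $\{\rho>R\}\subset E$;
\item if $p\to\infty$ and $\psi\to c_*$, then $D\mc E_p(\psi)\to\mc E'$ in operator norm.
\end{enumerate}
\end{proposition}
\begin{proof}
By uniqueness, an admissible solution with boundary values in $Y_R$ is $G$-invariant.

\medskip
{\noindent\em Step I: Compactness.}
Consider admissible solutions on $D_p$, with $p\to\infty$, whose boundary values converge in $Y_R$ to a constant $c$ with $|c|<\eta R/10$. On each fixed annulus $\{R\leq\rho\leq R_1\}\subset E$ they have bounded gradient. There they solve uniformly elliptic equations in $k-1$ variables, whose coefficients converge smoothly. By the interior and boundary H\"older gradient estimates and the Schauder estimates \cite[Chapters 6 and 13]{GT}, a subsequence converges in $C^2$ up to $\{\rho=R\}$, and smoothly in the interior. The limit is admissible, so it equals $u_c$ by Lemma \ref{lem:coercive}. This will give (1).

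\medskip
{\noindent\em Step II: Existence.}
Let $\mc U\subset Y_R$ be the $\delta$-neighborhood of the segment of constants $[0,c_*]$, where $\delta<\min\{c_*,\eta R/10-c_*\}$. Let $u$ be an admissible solution with boundary values in $\mc U$. The function $1/W$ is the vertical component of the unit normal of the minimal cone $\operatorname{graph}U$. It is therefore superharmonic on this cone, and it is homogeneous of degree zero. So $W$ attains its maximum on $\partial D_p$. Since $|u_c'|\leq\eta/2$, Step I shows that for $\delta$ small and $p$ large,
\begin{equation}\label{eq:improve}
|\nabla u|^2+u^2/N<\eta^2\quad\text{on }D_p .
\end{equation}

For $x\in S$ we have $\big||x_i|-\sqrt p\big|\leq2|w_i|$. Hence $x$ lies within spherical distance $\pi\rho(x)$ of the orbit $\{w=0\}$. Together with \eqref{eq:improve}, this gives $|u|\leq(1+\pi)\eta\rho$. Thus both admissibility inequalities hold strictly.

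Now fix $p$. The set of $\psi\in\mc U$ which have an admissible solution contains $0$. It is closed by the elliptic estimates on $D_p$. It is open by Lemma \ref{lem:coercive}, the implicit function theorem and the strict inequalities. So it is all of $\mc U$, and the solution is $C^1$ in $\psi$. If $\psi>0$, we test \eqref{eq:graph} with $\min\{u,0\}$ and conclude from Lemma \ref{lem:hardy} that $u\geq0$.

\medskip
{\noindent\em Step III: Convergence of the derivative.}
Let $p_i\to\infty$, $\psi_i\to c_*$ and $\|\chi_i\|_{Y_R}\leq1$. After passing to a subsequence, $\chi_i\to\chi$ in $C^2$, and so $\mc E'\chi_i\to\mc E'\chi$. Let $v_i$ solve the linearized equation at $u_{p_i,\psi_i}$ with boundary values $\chi_i$. Subtract from $v_i$ an extension of $\chi_i$ supported in $\{\rho\leq R+1\}$ and apply Lemmas \ref{lem:hardy} and \ref{lem:coercive}. This shows that the $v_i$ have uniformly bounded energy. By Step I and local Schauder estimates, they converge to a finite energy solution of the linearized equation at $u_*$ with boundary values $\chi$. The convergence is smooth near $\{\rho=R+1\}$. Hence $D\mc E_{p_i}(\psi_i)\chi_i-\mc E'\chi_i\to0$, which proves (2).
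\end{proof}

\subsection{Hyperspheres with prescribed mean curvature}
The function $\partial_cu_c|_{c=c_*}$ has finite energy and equals $1$ at $\rho=R$. By Lemma \ref{lem:coercive}, it spans the radial finite energy solutions of the linearized equation on $D_\infty$. The corresponding normal variation extends along the profile curve to a nonzero solution $\zeta$ of $L_0\zeta=0$ on $Z\setminus\{o\}$.

Choose a smooth function $h=h(\rho,t)$, supported in a small disk inside $\{0<\rho<R-1\}$, such that
\begin{equation}\label{eq:pairing}
\int h\,\zeta\,m\,ds\neq0 .
\end{equation}
For large $p$ we regard $h$ as a $G$-invariant function on $S^N$. It vanishes near all singular orbits.

Let $Z'=Z\cap\{\rho\leq R+1\}$. Fix a smooth $O(E)$-equivariant vector field $V$ along $Z$ with $\langle V,n\rangle>0$, and with $V=\partial_t$ near $o$ and on $\{\rho\geq R-1\}$. Let $X^j$ be the space of $\Sk$-invariant $C^{j,1/2}$ functions on $Z'$. For small $\varphi\in X^2$, put
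\[ Z_\varphi=\{q+\varphi(q)V(q):q\in Z'\}. \]
This is an embedded disk, and its part in $\{\rho\geq R\}$ is the graph of $u_\varphi:=u_*+\varphi$. On a neighborhood of the origin in $X^2\times\R$, define a map into $X^0\times Y_{R+1}\times\R$ by
\[
\mc F_p(\varphi,\lambda)=\Big((H_p-\lambda h)\big|_{Z_\varphi},\ \ u_\varphi|_{\rho=R+1}-\mc E_p\big(u_\varphi|_{\rho=R}\big),\ \ \varphi(o)\Big).
\]

\begin{lemma}\label{lem:sphere}
Let $p$ be large and $(\varphi,\lambda)$ small, and suppose that the first two components of $\mc F_p(\varphi,\lambda)$ vanish. Then the lift of $Z_\varphi$ extends to a smooth, $G$-invariant, embedded hypersurface $\Sigma\subset S^N$ with mean curvature $\lambda h$. It is diffeomorphic to $S^{N-1}$ and is not an equator.
\end{lemma}
\begin{proof}
Let $\psi=u_\varphi|_{\rho=R}$. On $\{R\leq\rho\leq R+1\}$, the functions $u_\varphi$ and $u_{p,\psi}$ are admissible solutions of \eqref{eq:graph} with the same boundary values. So they agree there. Hence the lift of $Z_\varphi$ and the graph of $u_{p,\psi}$ fit together to form a closed embedded hypersurface $\Sigma$ with mean curvature $\lambda h$. It is smooth by elliptic regularity.

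Reparametrizing the profile curve gives a diffeomorphism from the ball $\{\rho\leq R+1\}\subset E$ to $Z'$, and hence to $Z_\varphi$, which is the graph map on $\{\rho\geq R\}$. Take its product with the identity of $(S^{p-1})^k$, and extend it over $D_p$ by the graph map. The result is a diffeomorphism $S\to\Sigma$.

The only $G$-invariant equator is $\{t=0\}$, while $\Sigma$ has points with $t$ close to $-a_*$.
\end{proof}

By \eqref{eq:limit} and Proposition \ref{prop:exterior}(2), as $(p,\varphi,\lambda)\to(\infty,0,0)$ the derivative $D\mc F_p(\varphi,\lambda)$ converges in operator norm to the operator
\[
\mc L(\varphi,\lambda)=\Big(L\big(\langle V,n\rangle\varphi\big)-\lambda h,\ \ \varphi|_{\rho=R+1}-\mc E'\big(\varphi|_{\rho=R}\big),\ \ \varphi(o)\Big).
\]

\begin{lemma}\label{lem:iso}
The operator $\mc L$ is an isomorphism.
\end{lemma}
\begin{proof}
Up to a compact operator, $\mc L$ is a Dirichlet problem with one extra unknown and one extra equation. So it is Fredholm of index zero.

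Suppose that $\mc L(\varphi,\lambda)=0$. By Lemma \ref{lem:coercive} on the annulus, $\varphi$ extends to the end of $Z$ as a finite energy solution of the linearized equation. Then $y=\langle V,n\rangle\varphi$ satisfies $Ly=\lambda h$ on all of $Z$, and it is $O(E)$-invariant by Proposition \ref{prop:jacobi}. Near $o$ it is a regular radial solution of $L_0y=0$ with $y(o)=0$, so it vanishes there. On the end it is a multiple of $\zeta$. Green's formula now gives $\lambda\int h\zeta m\,ds=0$. By \eqref{eq:pairing} we get $\lambda=0$, and then $y=0$ by uniqueness for ODEs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pmc}]
We first solve the limit problem. Shoot from $(0,-a)$ with the equation $H_\infty=\lambda h$, and define $M(a,\lambda)$ from the height and slope at $\rho=R$, as before. This is a smooth function near $(a_*,0)$, and $M(a,0)=M(a)$.

We claim that $\partial_\lambda M(a_*,0)\neq0$. Otherwise, the $\lambda$-derivative of these solutions would have the same value and slope at $\rho=R$ as a multiple of $\partial_cu_c|_{c=c_*}$. It would then give an element $(\varphi,1)$ of the kernel of $\mc L$, contradicting Lemma \ref{lem:iso}.

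So for small $\sigma$ there is a smooth function $\lambda(\sigma)$ with $\lambda(0)=0$ and $M(a_*-\sigma,\lambda(\sigma))=0$. By Proposition \ref{prop:sign}, $\lambda(\sigma)$ vanishes only at $\sigma=0$ and changes sign there. The corresponding hypersurface of revolution agrees with the graph of some $u_c$ for $\rho\geq R$. Its part in $\{\rho\leq R+1\}$ is $Z_{\varphi_\sigma}$, where $\varphi_\sigma(o)=\sigma$ and $\varphi_\sigma\to0$ smoothly as $\sigma\to0$. Write $z_\sigma=(\varphi_\sigma,\lambda(\sigma))$.

Choose $r>0$ so small that, for all large $p$, Lemma \ref{lem:sphere} applies on the closed ball $B_r\subset X^2\times\R$ and $\|\mathrm{Id}-\mc L^{-1}D\mc F_p\|\leq\frac12$ there. Then choose $\sigma_0>0$ so small that the preceding paragraph applies and $z_\sigma\in B_{r/4}$ for $|\sigma|\leq\sigma_0$. By \eqref{eq:limit} and Proposition \ref{prop:exterior}(1),
\[ \mc F_p(z_\sigma)\to(0,0,\sigma)\quad\text{as }p\to\infty,\text{ uniformly for }|\sigma|\leq\sigma_0 . \]
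Hence, for large $p$, the map
\[ z\mapsto z-\mc L^{-1}\big(\mc F_p(z)-(0,0,\sigma)\big) \]
is a contraction of $B_r$. Its fixed point $(\varphi_{p,\sigma},\lambda_p(\sigma))$ is continuous in $\sigma$, and it converges to $z_\sigma$ uniformly as $p\to\infty$. In particular $\lambda_p(-\sigma_0)\lambda_p(\sigma_0)<0$ for large $p$. Lemma \ref{lem:sphere} provides the hyperspheres $\Sigma_\sigma$.
\end{proof}

\subsection{Minimal hyperspheres}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:pmc}, there is $\sigma_p$ with $\lambda_p(\sigma_p)=0$. Then $\Sigma^{k,p}:=\Sigma_{\sigma_p}$ is a non-equatorial embedded minimal hypersphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
We show that, for $p$ large depending on $k$, the number $k$ can be recovered from the congruence class of $\Sigma=\Sigma^{k,p}$. Since $\lambda(\sigma)$ vanishes only at $0$, we have $\sigma_p\to0$. So the image of $\Sigma$ in the orbit space converges locally to $Z$ in $C^2$.

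Let $\nu$ be the unit normal of $\Sigma$. For $e\in\R^{N+1}$, let $q(e)$ be the average of $\langle\nu,e\rangle^2$ over $\Sigma$. This quadratic form is $G$-invariant and has trace one. Hence the $x_0$-axis is an eigenline, and the remaining eigenvalues are equal and at most $1/N$. On the graph over $D_p$ we have $\langle\nu,\partial_{x_0}\rangle^2=W^{-2}\geq\frac12$. On the rest of $\Sigma$, the average of this function converges to a positive number. So for large $p$, the $x_0$-axis is the top eigenline of $q$.

The minimum of $t$ on $\Sigma$ tends to $-a_*$. The maximum tends to infinity, because $u_*$ is unbounded. This determines the orientation of the axis. Finally, $t\geq0$ on the graph over $D_p$, and $t|_Z$ has a unique minimum, which is nondegenerate. So $x_0$ attains its minimum on $\Sigma$ exactly along one principal orbit, of dimension $N-k$. This determines $k$.

Now let $\mc P$ be a finite set of odd primes. If $N$ is sufficiently large and has at least $\ell$ divisors in $\mc P$, then $S^N$ contains $\ell$ non-congruent examples. By the Chinese remainder theorem, the density of such $N$ is the probability that at least $\ell$ of a family of independent events, with probabilities $1/k$ for $k\in\mc P$, occur. The sum of the reciprocals of the primes diverges, so this probability tends to one as $\mc P$ exhausts the odd primes.
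\end{proof}

\begin{remark}
The $k$ blocks are taken of equal size so that $\Sk$ acts. This symmetry removes the spherical harmonics of degrees one and two in Proposition \ref{prop:jacobi}. We have not excluded Jacobi fields of $Z$ in these two degrees, and this is why our argument requires $k$ to divide $N$.
\end{remark}

\appendix

\section{A bound for the first maximum}\label{app:radius}

\begin{proof}[Proof of Lemma \ref{lem:radius}]
Write $m_0(\rho)=m_0(\rho_0)e^{-\Phi(\rho)}$. Then $\Phi(\rho_0)=\Phi'(\rho_0)=0$ and $\Phi'=-b$. For $\rho\geq\rho_0$ we have $2\leq\Phi''\leq4$, and therefore
\begin{equation}\label{eq:Phi}
(\rho-\rho_0)^2\leq\Phi\leq2(\rho-\rho_0)^2,\qquad b^2\leq8\Phi .
\end{equation}
Let the first maximum be $\rho_+=f_a(t_+)$, and suppose that $\rho_+^2\geq\mu+3$. The tangent line of the logarithm at $9/2$ gives $\log(2+y)\leq1+\frac29y$. Hence
\[ \Phi_+:=\Phi(\rho_+)\geq3+\frac\mu2-\frac\mu2\log\Big(2+\frac6\mu\Big)\geq\frac73 . \]

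Starting from the maximum, follow the curve forward if $t_+\geq0$ and backward if $t_+<0$. In both cases $\tau=|t|$ increases and $\rho$ decreases until it is below $\rho_0$. Let $\beta=|\theta|$ and $J=e^{-\Phi}\cos\beta>0$. While $\rho\geq\rho_0$, equations \eqref{eq:IP} and \eqref{eq:f} become
\begin{equation}\label{eq:branch}
\frac{d\rho}{d\tau}=-\tan\beta,\qquad\frac{d\beta}{d\tau}=\tau\tan\beta+|b|,\qquad\frac{dJ}{d\rho}=\tau e^{-\Phi}\sin\beta .
\end{equation}
In particular $J\leq e^{-\Phi_+}$.

On $[\rho_0,\rho_0+\frac12]$ we have $\Phi\leq\frac12$. So there $\cos\beta\leq e^{-11/6}<0.16$, which gives $\beta>1.4$ and $\sin\beta>0.98$. Let $\tau_1$ be the value of $\tau$ at $\rho=\rho_0+\frac12$. Integrating the third equation of \eqref{eq:branch},
\[ e^{-\Phi_+}>0.98\,\tau_1\int_0^{1/2}(1-2r^2)\,dr>0.4\,\tau_1 . \]
Now integrate the second equation from the maximum, where $\beta=0$, and use \eqref{eq:Phi}:
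\[ 1.4<\tau_1\Big(\rho_+-\rho_0-\frac12+|b(\rho_+)|\Big)\leq\frac52e^{-\Phi_+}\Big((1+\sqrt8)\sqrt{\Phi_+}-\frac12\Big). \]
The right side is decreasing for $\Phi_+\geq\frac73$, and it is less than $1.3$ at $\Phi_+=\frac73$. This is a contradiction.
\end{proof}

\section{Oscillation about the cylinder}\label{app:osc}

\begin{proof}[Proof of Lemma \ref{lem:osc}]
We first show that $(f_a(0),f_a'(0))\to(\rho_0,0)$ as $a\to\infty$. For $t<0$ put $\xi=f_a-\theta/t$. By \eqref{eq:f},
\[ |t|\,\xi'=b(f_a)+\frac\theta{|t|},\qquad|\xi-f_a|\leq\frac\pi{2|t|},\qquad \xi(-a)=\frac\pi{2a}. \]
The function $b(f)$ has the sign of $\rho_0-f$, and $|b(f)|\geq2|f-\rho_0|$. Fix a large $T$. Whenever $t\leq-T$ and $|\xi-\rho_0|\geq3/T$, it follows that
\[ |t|\frac d{dt}|\xi-\rho_0|\leq-\frac1T . \]
Since $\int dt/|t|$ diverges, for large $a$ we get $|\xi-\rho_0|\leq3/T$ on $[-2T,-T]$. Thus $|f_a-\rho_0|\leq5/T$ on this interval, and $|f_a'|\leq10/T^2$ at some point of it. At that point, $I=m_0(f_a)/\sqrt{1+f_a'^2}$ is as close as we wish to its largest possible value $m_0(\rho_0)$, provided $T$ is large. Since $I$ is nondecreasing for $t<0$, the claim follows.

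Now divide $f_a-\rho_0$ by the norm of its Cauchy data at $t=0$. Along a subsequence of any sequence $a\to\infty$, these functions converge locally smoothly to a nonzero solution of
\[ \phi''-t\phi'+4\phi=0. \]
The derivative $q=\phi'$ is then a nonzero solution of $q''-tq'+3q=0$. One solution of this equation is $q_0=t^3-3t$, which has three zeros. If $q$ is not a multiple of $q_0$, then $(q/q_0)'$ is a nonzero multiple of $e^{t^2/2}/q_0^2$, so $q$ vanishes in each of the four components of $\{q_0\neq0\}$. In either case $q$ has at least three simple zeros. The same is therefore true of $f_a'$ for all large $a$.
\end{proof}

\end{document}
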